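# Classification of blow-up at a quantized singular source of the Liouville equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly when solutions of $-\Delta u=|z|^{2N}He^u$, $N\in\mathbb N$, can blow up at the origin, simply or non-simply. The criterion is necessary and sufficient for every $N$, both for convergent coefficients and for an arbitrary fixed smooth coefficient. It replaces the gradient, Hessian and higher-order vanishing theorems in the literature, which we show to be false. For the Dirichlet problem on an arbitrary domain, we decide whether blow-up solutions exist outside explicit borderline cases. For every $N$ we also construct a domain on which non-simple blow-up occurs with a fixed pole and a constant coefficient.

## 1. Introduction

### 1.1 Setting

Fix an integer $N\ge1$ and put $n=N+1$. Let $\Omega\subset\mathbb C$ be a smooth bounded domain containing $0$. We write $\partial,\bar\partial$ for the Wirtinger derivatives and $\boldsymbol\delta_p$ for the Dirac mass at $p$.

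A *blow-up sequence* is a sequence of classical solutions of
$$-\Delta u_k=|z|^{2N}H_ke^{u_k}\quad\text{in }\Omega \tag{1}$$
with the following properties:

- $\|\log H_k\|_{C^{n+1}(\bar\Omega)}$, $\int_\Omega|z|^{2N}e^{u_k}$ and $\operatorname{osc}_{\partial\Omega}u_k$ are bounded;
- $\max u_k\to\infty$, while $u_k$ is bounded above on compact subsets of $\bar\Omega\setminus\{0\}$.

The sequence is *simple* if $\sup(u_k+2n\log|z|)$ is bounded, and *non-simple* if this quantity tends to infinity. Put
$$U_\beta(y)=\log\frac{8n^2}{(1+|y^n-\beta|^2)^2},\qquad \rho_\beta=|y|^{2N}e^{U_\beta}=-\Delta U_\beta .$$

We use two standard facts, due to Bartolucci–Tarantello [BT1, BT2] and Kuo–Lin [KL], together with the classification of entire solutions in [PT]. After passing to a subsequence, $H_k\to H$ in $C^n$ and the following hold.

**(A)** There are constants $C_k$ and a harmonic function $\phi$ on $\Omega$ such that $u_k-C_k\to-4n\log|z|+\phi$ in $C^2_{loc}(\Omega\setminus\{0\})$. The measures $\mu_k=-\Delta u_k\,dA$ converge to $8\pi n\boldsymbol\delta_0$.

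**(B)** For some $\delta_k\to0$, the images of $\mu_k$ under $z\mapsto z/\delta_k$ converge weakly to a measure $\nu$ of mass $8\pi n$. In the simple case $\nu=\rho_\beta\,dA$ with $\beta\in\mathbb C$. In the non-simple case $\nu=8\pi\sum_{y^n=\beta}\boldsymbol\delta_y$ with $|\beta|=1$.

Define the *eccentricity* by $\sigma=|\beta|$ in the simple case and $\sigma=\infty$ in the non-simple case. We call $(H,\phi,\sigma)$ the *data* of the sequence and put
$$h=He^\phi .$$
On a disc centred at $0$, the function $\phi$ is, up to constants, the limit of the harmonic extensions of $u_k|_{\partial\Omega}$. The problem is to decide which data occur.

### 1.2 Previous results

Wei and Zhang state that non-simple blow-up forces $\nabla\log h(0)=0$ [WZ1] and $\Delta\log h(0)=0$ [WZ2]. D'Aprile, Wei and Zhang [DWZ3] state that it forces $D^2\log h(0)=0$, and that the derivatives of order at most $2^M+1$ vanish when $N\ge2^{M+1}$. In [DWZ1, Theorem 1.1] they state that
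$$\Delta u+\lambda e^u=4\pi N\boldsymbol\delta_0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega \tag{2}$$
has no non-simple blow-up on any domain.

On the existence side, del Pino, Esposito and Musso [DEM1] construct polygonal configurations of bubbles with a moving pole. Most other results concern the problem
$$-\Delta v=\lambda|z|^{2N}Ve^v\ \text{ in }\Omega,\qquad v=0\ \text{ on }\partial\Omega \tag{3}$$
on the unit disc, with $\nabla V(0)=0$.

- Non-simple blow-up is known for special fixed potentials; see [DWZ2] and its references.
- For $N=1$ and nondegenerate $D^2V(0)$, blow-up at $0$ occurs if and only if $\det D^2V(0)>0$ [DWZ4].
- The recent paper [DWZ5] gives sufficient conditions for simple blow-up when the low-order derivatives of $V$ vanish. For odd $N$ it constructs non-simple sequences with $k$-dependent potentials, and it observes that [WZ2] needs an extra hypothesis when $N=1$. It leaves open the optimal vanishing order for general $N$, and describes non-simple blow-up for fixed potentials as largely open.

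The vanishing theorems of [WZ1, DWZ3] are incorrect. On $B_{1/2}$, Liouville's formula with developing map $k^2\big((z/(1-z))^n-k^{-1}\big)$ gives the following solutions of (1) with $H_k\equiv1$:
$$u_k=\log\frac{8n^2k^{-4}|1-z|^{2N}}{\big(k^{-4}|1-z|^{2n}+|z^n-k^{-1}(1-z)^n|^2\big)^2}.$$
At the zeros of the developing map, $|z|^{2n}e^{u_k}\sim 8n^2k^2$. So this is a non-simple blow-up sequence. But $\log h=2N\log|1-z|$, and hence $\partial^j\log h(0)\neq0$ for every $j\ge1$.

(The mass bound in [WZ1, WZ2, DWZ3] is printed without the weight $|z|^{2N}$. By (A), no blow-up sequence satisfies that bound, so we read it with the weight.)

The underlying reason is that (1) is invariant under holomorphic changes of variable, while those vanishing conditions are not.

### 1.3 Results

Let $\ell_*=\lfloor n/2\rfloor+1$. For $1\le\ell\le\ell_*$, let $\mathcal H_\ell$ be the class of positive functions $H$ with
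$$\partial^p\bar\partial^q\log H(0)=0\qquad\text{for }1\le p,q<\ell .$$
Thus $\mathcal H_1$ imposes no condition. Let $\ell(H)$ be the largest $\ell\le\ell_*$ with $H\in\mathcal H_\ell$. These classes are preserved by holomorphic changes of variable fixing $0$, and by adding harmonic functions to $\log H$.

For holomorphic $\psi(w)=w+c_1w^2+c_2w^3+\cdots$, put
$$h^\psi=(h\circ\psi)\,|\psi'|^2\,|\psi/w|^{-2n-2}.$$
There is a unique such polynomial $\psi$ of degree at most $n$ with $\partial^jh^\psi(0)=0$ for $1\le j<n$ (see §2). We call it the *normal coordinate* of $h$. Using this $\psi$, define
$$a=a(h)=\frac{\partial^nh(0)}{n!\,h(0)},\qquad \kappa=\kappa_\ell(h)=\frac{\partial^\ell\bar\partial^\ell(\log h\circ\psi)(0)}{(\ell!)^2}\quad(2\ell\le n).$$
For example, $\kappa_1=\frac14\Delta\log H(0)$. Finally, put
$$\gamma(\sigma)=\frac1\pi\int_{\mathbb C}\frac{\operatorname{Re}(\zeta+\sigma)}{|\zeta+\sigma|}\,\frac{dA(\zeta)}{(1+|\zeta|^2)^2},\qquad\gamma(\infty)=1 .$$
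The integrand increases with $\sigma$, and $\gamma$ is an increasing homeomorphism from $[0,\infty]$ onto $[0,1]$.

**Theorem 1 (classification).** *Let $1\le\ell\le\ell_*$.*

*(i) The data of every blow-up sequence with $H_k\in\mathcal H_\ell$ satisfy*
$$\begin{cases}\sigma=0\ \text{ or }\ \kappa=0,&\text{if }2\ell<n,\\ 2|a|=\gamma(\sigma)\,|\kappa|,&\text{if }2\ell=n,\\ a=0,&\text{if }2\ell>n.\end{cases}\tag{4}$$

*(ii) Conversely, let $H\in\mathcal H_\ell$ and a harmonic function $\phi$ be smooth on $\bar\Omega$, and let $\sigma\in[0,\infty]$. If (4) holds, then $(H,\phi,\sigma)$ are the data of a blow-up sequence with $H_k\in\mathcal H_\ell$ and $H_k\to H$ in $C^\infty(\bar\Omega)$. If $\ell=\ell(H)$, one can take $H_k\equiv H$.*

The choice $\ell=1$ classifies blow-up with arbitrary convergent coefficients. The choice $\ell=\ell(H)$ classifies it for an arbitrary fixed coefficient.

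**Corollary 2 (non-simple blow-up).**

*(a) A smooth positive function $h$ arises from a non-simple blow-up sequence if and only if*
$$\Delta\log h(0)=0\quad(N\ge2),\qquad\qquad \frac{|\partial^2h(0)|}{h(0)}=|\partial\bar\partial\log h(0)|\quad(N=1).$$

*(b) A fixed smooth positive $H$ admits no non-simple blow-up sequence if and only if, for some $\ell\le N/2$, the $(\ell,\ell)$ entry is the only nonzero entry of the matrix $\big(\partial^p\bar\partial^q\log H(0)\big)_{1\le p,q\le\ell}$.*

Thus the conclusion of [WZ2] is correct for $N\ge2$. For varying coefficients it is then the only obstruction, at any order.

A *blow-up sequence for (3)* is a sequence of solutions such that $v_k+\log\lambda_k$ is a blow-up sequence. In that case $\phi$ is, up to a constant, the harmonic function $\phi_\Omega$ with boundary values $4n\log|z|$.

**Theorem 3 (Dirichlet problem).** *Fix any $\Omega$ and any positive $V\in C^\infty(\bar\Omega)$. Let $\ell=\ell(V)$ and $h=Ve^{\phi_\Omega}$.*

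*(a) If $2\ell<n$ and $\kappa\ne0$, then (3) has blow-up sequences, and all of them have $\sigma=0$.*

*(b) If $2\ell=n$, then (3) has blow-up sequences when $2|a|<|\kappa|$, and none when $2|a|>|\kappa|$. If $\kappa\neq0$, all of them satisfy $\gamma(\sigma)=2|a|/|\kappa|$.*

*(c) If $2\ell>n$ and $a\neq0$, then (3) has no blow-up sequence.*

In particular, if $N\ge2$ and $\Delta\log V(0)\neq0$, blow-up at the source occurs on every domain, whatever $\nabla V(0)$ is. For $N=1$, the unit disc and $\nabla V(0)=0$, the inequality $2|a|<|\kappa|$ is the condition $\det D^2V(0)>0$ of [DWZ4].

When both the potential and the boundary values are frozen, we do not classify the borderline cases left by Theorem 3. Some of them are treated on the disc in [DWZ2, DWZ5]. We show that they include non-simple blow-up for every $N$.

**Theorem 4 (all data fixed).**

*(a) For every $N\ge1$ there is a simply connected domain with real-analytic boundary on which (2) has solutions of bounded mass that blow up non-simply at $0$.*

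*(b) For odd $N$, problem (3) on the unit disc with $V=\exp(\operatorname{Re}z^n-|z|^n)$ has a non-simple blow-up sequence.*

Part (a) disproves [DWZ1, Theorem 1.1] for general domains. For $N=1$, part (b) shows that Laplacian vanishing fails even for a fixed analytic potential.

### 1.4 Method

Necessity follows from an exact identity for the Schwarzian of a solution. For constant $H$, this identity is the classical condition for an apparent singularity; see for instance [CLW]. For $N=1$ it corresponds to the Pohozaev identities of [DWZ3, §7].

We combine it with an estimate showing that solutions are almost $n$-fold symmetric in the normal coordinate. This estimate is independent of the heights of the bubbles, so no pointwise approximation by entire solutions is needed.

For existence we perturb $U_\beta$ with $\beta$ bounded, and we reach $\sigma=\infty$ through simple sequences, as in [DWZ5]. For constant coefficients, a condition on derivatives of order $n$ of the type $a=0$ goes back to [DEM1]. No result of [WZ1, WZ2] or [DWZ1]–[DWZ5] is used.

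## 2. The invariants

Let $\hat h=\sum_{j\le n}\hat h_jz^j$, where $\hat h_j=\partial^jh(0)/(j!\,h(0))$. Then
$$\widehat{h^\psi}=(\hat h\circ\psi)\,\psi'\,(\psi/w)^{-n-1}\pmod{w^{n+1}}.$$
Hence $a(h)=\operatorname{Res}_0(\hat hz^{-n-1}dz)$ satisfies $a(h^\psi)=a(h)$.

The coefficient of $w^j$ in $\widehat{h^\psi}$ is $\hat h_j+(j-n)c_j$ plus a polynomial in the $\hat h_i,c_i$ with $i<j$. This proves that the normal coordinate exists and is unique. It also shows that
$$(\hat h_1,\dots,\hat h_n)\mapsto(c_1,\dots,c_{n-1},a)$$
is a homeomorphism of $\mathbb C^n$. So by adding a harmonic polynomial of degree at most $n$ to $\phi$, we can prescribe $c_1,\dots,c_{n-1},a$ arbitrarily and continuously.

**Lemma 5.** *(a) Multiplying $h$ by $e^{2\operatorname{Re}(qz^n)}$ adds $q$ to $a$ and preserves $\kappa$. Multiplying $h$ by $e^{s|z|^{2\ell}}$ adds $s$ to $\kappa$ and preserves $a$.*

*(b) Let $\ell=\ell(H)\le n/2$, and let $f_{pq}$ be the coefficient of $z^p\bar z^q$ in $\log H$. If $f_{p\ell}=0$ for all $1\le p<\ell$, then $\kappa=f_{\ell\ell}\neq0$ for every $\phi$. Otherwise, for every $\phi$ there is a continuous family $(P_s)_{s\in\mathbb R}$ of harmonic polynomials of degree at most $n$, with $P_0=0$, such that multiplying $h$ by $e^{P_s}$ adds $s$ to $\kappa$ and preserves $a$.*

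*Proof.* Part (a) is immediate, since neither operation changes the normal coordinate. For (b), write $[w^\ell]$ for the coefficient of $w^\ell$. Since $H\in\mathcal H_\ell$,
$$\kappa=f_{\ell\ell}+2\operatorname{Re}\sum_{1\le p<\ell}f_{p\ell}\,[w^\ell]\psi^p .$$
The first claim follows because $H\notin\mathcal H_{\ell+1}$. Moreover, $[w^\ell]\psi^p$ equals $pc_{\ell-p}$ plus a polynomial in the $c_i$ with $i<\ell-p$. If $p\geq1$ is the least index with $f_{p\ell}\neq0$, then $\kappa$ is a nonconstant real-affine function of $c_{\ell-p}$. Vary this coefficient alone. ∎

For $2\ell\le n$, define
$$\Gamma=\frac1{8\pi n}\int y^{-n}|y|^{2\ell}\,d\nu(y).$$
In the non-simple case $\Gamma=1/\beta$. In the simple case
$$\Gamma=\Gamma(\beta)=\frac1\pi\int\frac{|\zeta|^{2\ell/n}}{\zeta}\,\frac{dA(\zeta)}{(1+|\zeta-\beta|^2)^2}.$$
We have $\Gamma(e^{i\theta}\beta)=e^{-i\theta}\Gamma(\beta)$. For $\beta>0$, the integral is real, and it is positive by comparing $\zeta$ with $-\bar\zeta$. Thus in all cases
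$$\beta\Gamma>0\ \text{ if }\sigma\ne0,\qquad\qquad|\Gamma|=\gamma(\sigma)\ \text{ if }2\ell=n. \tag{5}$$
When $2\ell>n$, all terms containing $\kappa\Gamma$ below are to be omitted.

## 3. The balance law

We allow a small extra term $\Lambda_k$ in the equation. It will be a Lagrange multiplier in §4.

**Proposition 6.** *Let $u_k$ solve $-\Delta u_k=|z|^{2N}H_ke^{\Lambda_k+u_k}$ in a fixed neighbourhood of $0$, and assume (A) and (B). Suppose that $H_k\in\mathcal H_\ell$, that $\log H_k$ is bounded in $C^{n+1}$, and that $H_k\to H$. Suppose that $\Lambda_k(z)=\tau_kL_k(z/\delta_k)$, where $0\le\tau_k\to0$ and the $L_k$ are smooth, supported in a fixed compact subset of $\mathbb C\setminus\{0\}$, and converge to $L$ in $C^1$. Then*
$$8\pi\big(na\,\delta_k^n+\ell\kappa\Gamma\,\delta_k^{2\ell}\big)+\frac{\tau_k}n\int y^{1-n}\,\partial L\,d\nu=o\big(\delta_k^n+\delta_k^{2\ell}+\tau_k\big).\tag{6}$$

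Theorem 1(i) follows at once from (6) with $\tau_k=0$, together with (5).

Put $\vartheta=z\partial$, $\omega=e^{2\pi i/n}$ and $A_r=\{r/2<|z|<2r\}$. Write $\langle\,\cdot\,\rangle_r$ for the mean over $A_r$.

**Lemma 7 (approximate symmetry).** *For every real $\eta\in C^3(\bar A_r)$,*
$$\sup_{z\in A_r}|\eta(\omega z)-\eta(z)|\le C(n)\,\big\langle|\vartheta(\vartheta-n)\eta|\big\rangle_r .$$

*Proof.* By scaling, take $r=1$. Write $z=e^{t+i\theta}$ and $\eta=e^{nt}\xi$. Then $4\vartheta(\vartheta-n)\eta=e^{nt}(g_1-2ig_2)$, with the real functions
$$g_1=\xi_{tt}-\xi_{\theta\theta}-n^2\xi,\qquad g_2=\xi_{t\theta}.$$
Fix $\theta$ and put $X(t)=\xi(t,\theta+2\pi/n)-\xi(t,\theta)$. In the following integrals, $s$ runs over $[0,2\pi/n]$ and functions are evaluated at $(t,\theta+s)$. We have $X'=\int g_2\,ds$. Integration by parts gives
$$X=-\frac1n\int\sin(ns)\,(\xi_{\theta\theta}+n^2\xi)\,ds=\frac1n\int\sin(ns)\,g_1\,ds+\frac1{n^2}\frac d{dt}\int(1-\cos ns)\,g_2\,ds .$$
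The formula for $X'$ bounds the oscillation of $X$ by $\|g_2\|_{L^1}$. Testing the formula for $X$ against a fixed bump function of $t$ bounds a weighted mean of $X$ by $C(\|g_1\|_{L^1}+\|g_2\|_{L^1})$. ∎

*Proof of Proposition 6.* We drop the index $k$. All constants are independent of $k$, and $k$ is large.

**Step 1. Normalization.** Subtract from $\log H_k$ its Taylor terms $z^j,\bar z^j$ with $0\le j\le n$, and add them to $u$. This does not change $h$.

A change of variable $\psi=w+O(w^2)$ preserves the hypotheses if we compose $H_k$ and $\Lambda$ with $\psi$ and replace $u$ by
$$u\circ\psi+\log|\psi'|^2+N\log|\psi/w|^2 .$$
It replaces $h$ by $h^\psi$ and leaves $\nu$ and $L$ unchanged. Apply this with the normal coordinate of $h$. Then
$$\phi=\text{const}+2\operatorname{Re}(az^n)+O(|z|^{n+1}).$$

Fix a small $r_0>0$ and define
$$S=\vartheta^2u-n\vartheta u-\tfrac12(\vartheta u)^2,\qquad s_j=\frac1{2\pi i}\oint_{|z|=r_0}Sz^{-j-1}dz .$$
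By (A), $S\to\vartheta^2\phi+n\vartheta\phi-\frac12(\vartheta\phi)^2$ away from $0$.

Now make a further change of variable $w+\sum_{1\le j<n}c_jw^{j+1}$ with $c$ small. For $1\le j<n$, the coefficient of $w^j$ in the new $\phi$ is $(j-n)c_j+O(|c|^2)$. Hence the continuous maps $c\mapsto(s_1,\dots,s_{n-1})$ converge uniformly near $c=0$ to a map with components
$$j(j^2-n^2)c_j+O(|c|^2).$$
By Brouwer degree they have zeros $c^k\to0$. We make the corresponding change of variable for each $k$, and obtain
$$s_1=\dots=s_{n-1}=0,\qquad s_n\to2n^2a. \tag{7}$$

In these coordinates $f=\log H_k$ has the expansion
$$f=\sum f_{pq}z^p\bar z^q+O(|z|^{n+1}), \tag{8}$$
where the sum is over $p,q\ge1$ with $\max(p,q)\ge\ell$ and $p+q\le n$. The remainder keeps its order when $\vartheta$ is applied. In particular $|f|+|\vartheta f|\le C|z|^{\ell+1}$. If $2\ell\le n$, then $f_{\ell\ell}\to\kappa$.

Let $G=-\Delta u=|z|^{2N}e^{f+\Lambda+u}$ be the density of $\mu$, and put
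$$\varepsilon=\delta^{\ell+1}+\delta^n+\tau .$$

**Step 2. Rough estimates.** Let $B=B_{10r_0}$. By (B), we can fix $R$ so that the $\mu$-mass of $B\setminus\{10\delta/R<|z|<R\delta/10\}$ is at most $\pi$. Call a radius $r\le r_0$ *central* if $\delta/R\le r\le R\delta$. We claim that
$$\Big\langle e^{\frac12(1-\frac1n)(u-\inf_{A_r}u)}\Big\rangle_r\le C\quad\text{for all }r\le r_0, \tag{9}$$
$$\operatorname{osc}_{A_r}u\le C\quad\text{for non-central }r, \tag{10}$$
$$\int_{B_{r_0}}|z|^s\,d\mu\le C\delta^s\quad\text{for }|s|\le2n-1. \tag{11}$$

By (A), $u$ differs from the logarithmic potential of $\mu|_B$ by a harmonic function of bounded oscillation. So for $z\in A_r$ and $r\le 2r_0$,
$$u(z)-\inf_{A_r}u\le C+\frac1{2\pi}\int_B\log\Big(1+\frac{4r}{|z-\zeta|}\Big)d\mu(\zeta). \tag{12}$$

Suppose that, for a fixed $c>0$, all discs of radius $cr$ centred in $A_r$ have mass at most $M$. Cover $A_r$ by boundedly many discs of half that radius, and apply Jensen's inequality to (12) as in [BM]. This gives $\langle e^{\alpha(u-\inf_{A_r} u)}\rangle_r\le C$ whenever $\alpha M<4\pi$. For central $r$ we may take any $M>8\pi$, since the atoms of $\nu$ have mass at most $8\pi$. For the other radii we may take $M=\pi$. This proves (9).

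For non-central $r$ we can take $\alpha=2$ on each of $A_{r/2},A_r,A_{2r}$. On each of them $r^{2n}e^{\inf u}\le C$, by the mass bound. So $r^2G$ has bounded mean square there, and Cauchy–Schwarz in (12) gives (10).

Let $\bar u(r)$ be the circular mean of $u$. By (10), $\mu(A_r)\asymp r^{2n}e^{\bar u(r)}$ for non-central $r$. Also
$$r\frac d{dr}\big(2n\log r+\bar u\big)=2n-\frac{\mu(B_r)}{2\pi}.$$
This is at least $2n-\frac12$ for $r<\delta/R$, and at most $-2n+\frac12+o(1)$ for $r>R\delta$. Thus $\mu(A_r)\le C\min(r/\delta,\delta/r)^{2n-2/3}$, which gives (11).

From now on, all integrals against $\mu$ are over $B_{r_0}$.

**Step 3. An exact identity.** We have $\bar\partial\vartheta u=-\frac14zG$ and $\vartheta(zG)=zG\,(n+\vartheta(f+\Lambda+u))$. Therefore
$$\bar\partial S=-\tfrac14\,zG\,\vartheta(f+\Lambda). \tag{13}$$
The right side is $O(|z|^{2n})$ at $0$. So the Taylor polynomial of $S$ of degree $n$ is holomorphic, say $\sum t_jz^j$, and $t_0=0$. Stokes' formula gives
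$$t_j=s_j+m_j,\qquad m_j=\frac1{4\pi}\int z^{-j}\,\vartheta(f+\Lambda)\,d\mu\qquad(0\le j\le n).$$
By (11),
$$\int|z|^{-j}\,|\vartheta(f+\Lambda)|\,d\mu\le C\varepsilon\delta^{-j}\qquad(0\le j\le n). \tag{14}$$

Let $x_j$ be the Taylor coefficient of $z^j$ in $\vartheta u$. The definition of $S$ gives
$$t_j=(j-n)x_j-\frac12\sum_{i=1}^{j-1}x_ix_{j-i}.$$
For $1\le j<n$ we have $t_j=m_j$ by (7). Induction and (14) then give $|x_j|\le C\varepsilon\delta^{-j}$. For $j=n$ the linear term is absent. Hence
$$\delta^n(s_n+m_n)=O(\varepsilon^2). \tag{15}$$

**Step 4. The non-radial moments are small.** By (13) and the Cauchy–Pompeiu formula,
$$S(z)=\sum_{j\ge0}s_jz^j+\frac1{4\pi}\int\frac{\zeta}{\zeta-z}\,\vartheta(f+\Lambda)(\zeta)\,d\mu(\zeta).$$
Here $|s_j|\le Cr_0^{-j}$ and $s_0=-m_0=O(\varepsilon)$. The mean of $|\zeta|/|\zeta-z|$ over $z\in A_r$ is bounded uniformly in $\zeta$ and $r$. So (7) and (14) give
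$$\langle|S|\rangle_r\le C(\varepsilon+r^n)\qquad(r\le r_0/4).$$

The function $\eta=e^{-u/2}$ satisfies $\vartheta(\vartheta-n)\eta=-\frac12S\eta$. By Lemma 7,
$$|\eta(\omega z)-\eta(z)|\le C(\varepsilon+r^n)\sup_{A_r}\eta\qquad\text{on }A_r. \tag{16}$$

Put $D(z)=u(\omega z)-u(z)$. If $|z|$ is non-central, (10) and (16) give $|D(z)|\le C(\varepsilon+|z|^n)$. (For $|z|>r_0/4$ this follows from (10) alone.) Consequently, for such $z$,
$$|G(\omega z)-G(z)|\le C\big(\varepsilon+|z|^n+|z|^{\ell+1}\big)G(z). \tag{17}$$

For $r\asymp\delta$, use the inequality $|\log x-\log x'|\le C\big(|x-x'|/\min(x,x')\big)^{1-1/n}$. Together with (9), (16) and $\varepsilon\ge\delta^n$, it gives
$$\langle|D|\rangle_r\le C\varepsilon^{1-1/n}\le C\varepsilon/\delta. \tag{18}$$

Let $P=z^{p-n}\bar z^q$, with $(p,q)$ as in (8) and $p\neq q$. Then $\omega^{q-p}\neq1$, and
$$(\omega^{q-p}-1)\int P\,d\mu=\int_{B_{r_0}}P(z)\big(G(\omega z)-G(z)\big)dA .$$
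Choose a radial cutoff $\chi_\delta$ at scale $\delta$, equal to $1$ at central radii and supported where $|z|\asymp\delta$. Since $G(\omega z)-G(z)=-\Delta D$, the part of the last integral containing $\chi_\delta$ equals $-\int D\,\Delta(\chi_\delta P)$. By (18) this is $O(\delta^{p+q-n-1}\varepsilon)$. By (17) and (11), the other part is $O(\delta^{p+q-n}\varepsilon)$. Since $p+q\ge\ell+1$, we obtain
$$\delta^n\int z^{p-n}\bar z^q\,d\mu=O(\delta^\ell\varepsilon). \tag{19}$$

**Step 5. Conclusion.** Insert (8) into $4\pi\delta^nm_n$. The contributions are as follows.

- The remainder contributes $O(\delta^{n+1})$.
- The terms with $p\ne q$ contribute $O(\delta^\ell\varepsilon)$, by (19).
- The terms with $p=q>\ell$ contribute $O(\delta^{2\ell+2})$.
- The term $p=q=\ell$, present when $2\ell\le n$, contributes $(8\pi n\ell\kappa\Gamma+o(1))\delta^{2\ell}$. Here we use (B), with uniform integrability supplied by (11).
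- The function $\Lambda$ contributes $\tau\int y^{1-n}\partial L\,d\nu+o(\tau)$.

Since $\varepsilon^2+\delta^\ell\varepsilon=o(\delta^n+\delta^{2\ell}+\tau)$, equations (7) and (15) give (6). ∎

## 4. Solutions up to a multiplier

Let $\beta$ range over a compact set. Let $F$ range over a set of real functions on $\mathbb C$ with $F(0)=0$ and uniformly bounded $C^{n+1}(\mathbb C)$ norms. All estimates in this section are uniform in $\beta$ and $F$, and integrals are over $\mathbb C$.

Write $\rho=\rho_\beta$ and
$$Z=\partial_\beta U_\beta=\frac{2(\bar y^n-\bar\beta)}{1+|y^n-\beta|^2},\qquad Z_0=\frac{1-|y^n-\beta|^2}{1+|y^n-\beta|^2}.$$
By [DEM2], the bounded solutions of $\Delta\xi+\rho\xi=0$ are spanned by $Z_0,\operatorname{Re}Z,\operatorname{Im}Z$.

Fix a nonzero smooth radial function $\chi\ge0$ with compact support in $\{1<|y|<2\}$. For $b\in\mathbb C$, put
$$L_b=\chi\operatorname{Re}(\bar bZ),\qquad E=\int L_b\,\rho Z .$$
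Since $\operatorname{Re}(\bar bE)=\int\chi\rho\,(\operatorname{Re}\bar bZ)^2$, we have $|E|\asymp|b|$.

Let $Y$ be the space of continuous real functions with finite norm $\|g\|=\sup(1+|y|)^{5/2}|g|$. Put $Kg=-\frac1{2\pi}\log|\cdot|*g$. The operator $K$ is symmetric and satisfies $|Kg|\le C\|g\|\log(2+|y|)$. If $\int g=0$, then $Kg\to0$ at infinity. In particular,
$$K(\rho Z)=Z,\qquad K(\rho Z_0)=Z_0+1 .$$

**Lemma 8.** *For small $d\in\mathbb C$, the system*
$$\rho+g=\rho\exp\big(F(d\,y)+L_b+Kg\big),\qquad\int g\chi Z=0 \tag{20}$$
*has a unique small solution $(g,b)\in Y\times\mathbb C$. This solution is $O(|d|)$, continuous in $(\beta,F)$, and of class $C^{n+1}$ in $d$ with uniform bounds.*

*Proof.* Each derivative in $d$ costs a factor $|y|$, and each derivative in $g$ costs a logarithm. Also $e^{Kg}\le(2+|y|)^{C\|g\|}$. Since $|y|^{n+1}\rho=O(|y|^{-3})$, the system is given by a $C^{n+1}$ map into $Y\times\mathbb C$ near $(g,b,d)=0$, with uniformly bounded derivatives. Its linearization in $(g,b)$ is
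$$(g,b)\mapsto\Big(g-\rho Kg-\rho L_b,\ \int g\chi Z\Big),$$
which is a compact perturbation of the identity.

Let $(g,b)$ be in the kernel. Testing with $Z$ gives $E=0$, so $b=0$. Testing with $Z_0$ then gives $\int g=0$. Hence $Kg$ is a solution of $\Delta\xi+\rho\xi=0$ that vanishes at infinity. So $g=\rho\operatorname{Re}(\bar cZ)$ for some $c\in\mathbb C$, and the constraint forces $c=0$. The linearization is therefore invertible, and the implicit function theorem applies. ∎

Take $d=\delta>0$ and put $u(z)=(U_\beta+Kg)(z/\delta)-2n\log\delta$. Then
$$-\Delta u=|z|^{2N}e^{F(z)+L_b(z/\delta)+u}\quad\text{in }\mathbb C,$$
and, uniformly on bounded sets,
$$u=\log\frac{8n^2\delta^{2n}}{(\delta^{2n}+|z^n-\beta\delta^n|^2)^2}+O\big(\delta|\log\delta|\big). \tag{21}$$
By elliptic estimates, $\tilde u=u-\log(8n^2\delta^{2n})$ tends to $-4n\log|z|$ in $C^{n+2}_{loc}(\mathbb C\setminus\{0\})$.

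It remains to arrange that $b=0$. Let $G=\rho+g$, let $\partial_\theta$ be the angular derivative in $y$, and put
$$J=-\int G\,\partial_\theta L_b .$$

**Lemma 9.** *Suppose $e^F\in\mathcal H_\ell$, and let $a,\kappa$ be the invariants of $e^F$. As $\delta\to0$,*
$$E=-8\pi\big(na\,\delta^n+\ell\kappa\Gamma(\beta)\,\delta^{2\ell}\big)+o(\delta^n+\delta^{2\ell}), \tag{22}$$
$$J=2n\operatorname{Im}(\beta E)+O(\delta|E|), \tag{23}$$
$$J=-16\pi n^2\operatorname{Im}(a\beta)\,\delta^n+O(\delta^{n+1}). \tag{24}$$

*Proof.* Since $\partial_yU_\beta=-ny^NZ$, integration by parts gives $\frac1n\int y^{1-n}(\partial L_b)\rho=E$. Given any sequence of parameters with $\delta\to0$, a subsequence satisfies the hypotheses of Proposition 6 with $\tau=|b|$ and $\phi=0$. The error $o(\tau)$ can be absorbed because $|b|\asymp|E|$. This proves (22), uniformly in the parameters.

Equation (23) follows from $\partial_\theta\rho=2n\operatorname{Im}(\beta Z)\rho$ and $\|g\|=O(\delta)$.

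To prove (24), we identify $J$ with an angular derivative of a reduced energy. We have
$$G=\text{const}\cdot|y|^{2N}\exp\big(F(\delta y)+L_b+KG\big).$$
The kernel $\partial_\theta\log|y-y'|$ is antisymmetric in $(y,y')$ and bounded by $\min(|y|,|y'|)/|y-y'|$. So $\int G\,\partial_\theta KG=0$. The identity $\int\partial_\theta G=0$ now gives
$$J=\int G\,\partial_\theta[F(\delta y)].$$

Along the solutions of (20), define
$$\Phi(d)=\int\Big(g-\rho\,(Kg+L_b)-\tfrac12gKg\Big).$$
Let a dot denote a real directional derivative in $d$, and let $\dot F$ be the corresponding derivative of $F(d\,y)$. Then $\dot g=G(\dot F+L_{\dot b}+K\dot g)$ and $\int gL_{\dot b}=0$. It follows that $\dot\Phi=\int G\dot F$. Therefore
$$J=\frac{\partial}{\partial\theta}\Phi(\delta e^{i\theta})\Big|_{\theta=0}.$$

By uniqueness in Lemma 8, replacing $d$ by $\omega d$ replaces $(g,b)$ by $(g(\omega\,\cdot),b)$. Hence $\Phi(\omega d)=\Phi(d)$. So the Taylor polynomial of $\Phi$ of degree $n$ is a polynomial in $|d|^2$ plus $2\operatorname{Re}(\Phi_*d^n)$, where $\Phi_*=\partial_d^n\Phi(0)/n!$. Thus
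$$J=-2n\operatorname{Im}(\Phi_*)\,\delta^n+O(\delta^{n+1}).$$

Apply the Wirtinger derivative $\partial_d$ repeatedly to (20) at $d=0$. Since $\partial_d^j[F(d\,y)]_{d=0}=y^j\partial^jF(0)$, induction shows that $\Phi_*$ depends only on $\beta$ and on $\partial^jF(0)$ for $j\le n$. To compute $\Phi_*$, we may therefore replace $F$ by a function with the same values of $\partial^jF(0)$ that is harmonic near $0$. This does not change $a$.

For that function, (22) holds with $\ell=\ell_*$ and gives $E=-8\pi na\delta^n+o(\delta^n)$. Comparison with (23) gives $\operatorname{Im}\Phi_*=8\pi n\operatorname{Im}(a\beta)$, which proves (24). ∎

## 5. Proofs of the existence statements

### Proof of Theorem 1(ii)

We use compact families $h'=H'e^{\phi'}$ of the perturbations of $h$ given by Lemma 5. Here $\phi'$ is harmonic, and $H'=H$ unless stated otherwise. Let $F$ be a compactly supported smooth extension of $\log(h'/h'(0))$ from $\bar\Omega$, depending continuously on the parameters.

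If $b=0$, then $u+\phi'-\log h'(0)$ solves (1) with coefficient $H'$. By (21), for finite $\sigma$ it suffices to find parameters with $b=0$ such that $h'\to h$ and $|\beta|\to\sigma$ as $\delta\to0$.

We use the following consequence of degree theory. Continuous maps of a disc into $\mathbb R^2$ that converge uniformly to an invertible linear map have zeros tending to $0$.

*Case 1: $2\ell\ge n$ and $\sigma<\infty$.* By (4) and (5), there is $\beta$ with $|\beta|=\sigma$ and $na+\ell\kappa\Gamma(\beta)=0$. Take $h'=he^{2\operatorname{Re}(qz^n)}$ with $|q|\le1$. By (22), $\delta^{-n}E\to-8\pi nq$ uniformly. So $E=0$ for some $q=q(\delta)\to0$.

*Case 2: $2\ell<n$ and $\kappa\neq0$.* Here $\sigma=0$. Take $h'=h$ and fix $r>0$. By (22) and (5), $\kappa\operatorname{Re}(\beta E)<0$ on $|\beta|=r$ for small $\delta$. Hence $E$ vanishes somewhere in $|\beta|<r$. Let $r\to0$.

*Case 3: $2\ell<n$, $\kappa=0$ and $0<\sigma<\infty$.* Choose $\beta$ with $|\beta|=\sigma$ and $a\beta\in\mathbb R$. Lemma 5 gives a continuous family $h'=h_{s,t}$, for $s^2+t^2\le1$, with
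$$h_{0,0}=h,\qquad\kappa_\ell(h_{s,t})=s,\qquad a(h_{s,t})=a+it/\beta .$$
In general we take $H'=He^{s|z|^{2\ell}}\in\mathcal H_\ell$. If $\ell=\ell(H)$, Lemma 5(b) allows us to keep $H'=H$. By (22) and (24),
$$\big(\delta^{-2\ell}\operatorname{Re}(\beta E),\ \delta^{-n}J\big)\to\big(-8\pi\ell\,\beta\Gamma(\beta)\,s,\ -16\pi n^2\,t\big)$$
uniformly. So $\operatorname{Re}(\beta E)=J=0$ for some $(s,t)\to0$. Then (23) gives $|E|\le C\delta|E|$, and hence $b=0$.

*Case 4: the remaining values of $\sigma$.* These are $\sigma=\infty$, and $\sigma=0$ when $2\ell<n$ and $\kappa=0$. Choose $\sigma_j\in(0,\infty)$ with $\sigma_j\to\sigma$. If $2\ell=n$, add to $\phi$ the harmonic polynomial from Lemma 5(a) that replaces $a$ by $\gamma(\sigma_j)a$. Otherwise keep $\phi$. This gives data $(H,\phi_j,\sigma_j)$ that satisfy (4), with $\phi_j\to\phi$.

Realize these data by Case 1 or Case 3. From the $j$-th sequence, choose one solution for which $\delta$, $\sigma_j\delta^n$, the perturbation parameters and the error in (21) on $\bar\Omega$ are all less than $1/j$. By (21), the chosen solutions form a blow-up sequence with data $(H,\phi,\sigma)$. ∎

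### Proof of Corollary 2

Part (a) is Theorem 1 with $\ell=1$ and $\sigma=\infty$.

For (b), take $\ell=\ell(H)$ and $\sigma=\infty$. If $2\ell\ge n$, Lemma 5(a) provides a $\phi$ that satisfies (4). If $2\ell<n$, we need a $\phi$ with $\kappa=0$. By Lemma 5(b), this fails to exist exactly when $f_{\ell\ell}$ is the only nonzero coefficient $f_{pq}$ with $1\le p,q\le\ell$. ∎

### Proof of Theorem 3

Everything except existence follows from Theorem 1(i). Assume either that $2\ell<n$ and $\kappa\neq0$, or that $2\ell=n$ and $2|a|<|\kappa|$. In the first case put $r=1$. In the second, choose $r$ with $2|a|<\gamma(r)|\kappa|$.

Let $\mathcal C$ be a small closed ball about $\phi_\Omega$ in the space of harmonic functions of class $C^{n+1,1/2}(\bar\Omega)$. For $\varphi\in\mathcal C$, let $F$ be the extension of $\log\big(Ve^\varphi/(Ve^\varphi)(0)\big)$ to $\mathbb C$ by a fixed bounded linear extension operator. Apply §4 with $|\beta|\le r$. If $\mathcal C$ and $\delta$ are small, (22) and (5) give
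$$\kappa\operatorname{Re}(\beta E)<0\qquad\text{for }\varphi\in\mathcal C,\ |\beta|=r. \tag{25}$$

Let $T(\varphi,\beta)$ be the harmonic function with boundary values $-\tilde u$. These boundary values tend to $4n\log|z|$ in $C^{n+2}(\partial\Omega)$, uniformly in $(\varphi,\beta)$. So for small $\delta$, $T$ is a continuous compact map into $\mathcal C$.

Let $\Pi$ be the nearest-point projection onto $\{|\beta|\le r\}$. By Schauder's theorem, the map
$$(\varphi,\beta)\mapsto\big(T(\varphi,\beta),\ \Pi(\beta+\kappa\bar E)\big)$$
has a fixed point. If $|\beta|=r$ there, then $\kappa\bar E$ is a nonnegative multiple of $\beta$, contradicting (25). So $|\beta|<r$ and $E=0$.

The function $v=\tilde u+\varphi$ then solves (3) with $\lambda=8n^2\delta^{2n}/(Ve^\varphi)(0)$. By (21), these solutions form a blow-up sequence as $\delta\to0$. ∎

## 6. Proof of Theorem 4

### Part (a)

Let $\mathbb D$ be the unit disc, and put
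$$Q(\zeta)=1+\zeta^2+\frac{\zeta^4}2+\frac{\zeta^5}5,\qquad\Psi(z)=\int_0^zQ(w^n)\,dw,\qquad\Omega=\Psi(\mathbb D).$$
For $|w|=1$ we have $\operatorname{Re}(1+w+w^2/2)=(\operatorname{Re}w+\frac12)^2+\frac14$. Hence $\operatorname{Re}Q\ge1/20$ on $\bar{\mathbb D}$. So $\Psi$ is injective on $\bar{\mathbb D}$ with $\Psi'\neq0$, and $\Omega$ is simply connected with analytic boundary.

Let $\mathcal W$ be the Banach algebra of absolutely convergent Laurent series on $|\zeta|=1$ with real coefficients. Let $\mathcal W_+$ be the subalgebra of power series. Define the bounded operator $\mathcal S:\mathcal W\to\mathcal W_+$ by
$$\mathcal S\sum b_j\zeta^j=b_0+2\sum_{j>0}b_j\zeta^j .$$
For real-valued $f\in\mathcal W$ we have $\operatorname{Re}\mathcal Sf=f$ on the circle.

For small real $x$ and for $q\in\mathcal W_+$, write
$$P=\Big(\frac{1-x\zeta}{\zeta-x}\Big)^2Qe^q=\sum_jP_j\zeta^j,\qquad M=\sum_{j\neq-1}\frac{P_j}{j+1}\zeta^{j+1}.$$
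By the implicit function theorem, the equation
$$q=\mathcal S\log(1+t|M|^2)$$
has a solution $q(x,t)$, analytic for small real $(x,t)$, with $q(x,0)=0$.

Let $\mathcal R(x,t)=P_{-1}$, which is the residue of $P$ at $\zeta=x$. Then
$$\mathcal R(x,0)=(1-x^2)\frac d{dx}\big[(1-x^2)Q(x)\big]=-2x^3+O(x^4).$$
At $(x,t)=(0,0)$ we have
$$M=M_0=-\zeta^{-1}+\zeta+\frac{\zeta^3}6+\frac{\zeta^4}{20},\qquad\partial_tq=\mathcal S|M_0|^2 .$$
The coefficient of $\zeta$ in $|M_0|^2$ is $1/120$, and $Q'(0)=0$. Hence $\partial_t\mathcal R(0,0)=1/60$. So $\mathcal R$ vanishes along a curve
$$t=120x^3+O(x^4).$$

Take a point of this curve with $x>0$ small, so that $t>0$. Then $M$ extends to a meromorphic primitive of $P$ in $\mathbb D$. Write $M=A/(\zeta-x)$ with $A$ holomorphic. By the maximum principle, $A\to\zeta M_0$ uniformly as $x\to0$, and this limit equals $-1$ at $0$. Define $v$ by
$$e^v=\frac{|M'|^2}{|Q|^2(1+t|M|^2)^2}=\frac{|1-x\zeta|^4\,|e^{q}|^2}{(|\zeta-x|^2+t|A|^2)^2}\asymp\frac1{(|\zeta-x|^2+t)^2}. \tag{26}$$
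The equation for $q$ gives $v=0$ on $\partial\mathbb D$. Liouville's formula gives $-\Delta v=8t|Q|^2e^v$. Therefore
$$u(\Psi(z))=v(z^n)+2N\log|z|$$
defines a solution of (2) on $\Omega$ with $\lambda=8n^2t$.

By (26), the mass $\lambda\int_\Omega e^u$ is bounded as $x\to0$, and $0$ is the only blow-up point. The regular part $u-2N\log|\cdot|+\log\lambda$ solves (1) with $H\equiv1$. At the points where $z^n=x$,
$$\lambda|\Psi(z)|^2e^{u(\Psi(z))}\asymp\frac{x^2}t\asymp\frac1x\to\infty .$$
So the blow-up is non-simple. ∎

### Part (b)

Here $\phi_\Omega=0$, $\ell(V)=n/2$, $a=1/2$ and $\kappa=-1$. By Theorem 3(b), every blow-up sequence has $\gamma(\sigma)=1$ and is therefore non-simple. It remains to produce one.

Put $W(\zeta)=e^{\operatorname{Re}\zeta-|\zeta|}$, so that $W\le1=W(0)$ and $V(z)=W(z^n)$. On $H^1_0(\mathbb D)$, consider
$$I(v)=\log\int e^v-\frac1{16\pi}\int|\nabla v|^2,\qquad I_m(v)=\log\int We^v-\frac1{2m}\int|\nabla v|^2\quad(0<m<8\pi).$$
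By Moser's inequality [M], $\sup I$ is finite and $I_m$ has a maximizer $v_m$.

The supremum of $I$ is not attained. Indeed, a maximizer would solve $-\Delta v=\lambda e^v$ with mass $8\pi$, whereas Pohozaev's identity forces the mass to be less than $8\pi$. So every maximizing sequence $w_j$ for $I$ has $\|\nabla w_j\|_2\to\infty$.

By the Chen–Li inequality [CL], the constant $1/(16\pi)$ in Moser's inequality can be lowered if fixed fractions of $\int e^v$ lie in two separated sets. Hence $e^{w_j}/\int e^{w_j}\rightharpoonup\boldsymbol\delta_p$ along a subsequence, for some $p\in\bar{\mathbb D}$.

For every automorphism $T$ of $\mathbb D$ we then have
$$I(w_j\circ T^{-1})\to\sup I+\log|T'(p)|^2 .$$
So $|T'(p)|\le1$ for all $T$, which forces $p=0$.

Since $W(0)=1$, testing with $w_j$ gives $\liminf_{m\to8\pi}I_m(v_m)\ge\sup I$. Since $I_m\le I$, the $v_m$ form a maximizing family for $I$. Consequently
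$$-\Delta v_m=\frac{mWe^{v_m}}{\int We^{v_m}}\rightharpoonup8\pi\boldsymbol\delta_0 .$$
Also $\int We^{v_m}\to\infty$. By the Brezis–Merle estimate [BM], $v_m$ is bounded on compact subsets of $\bar{\mathbb D}\setminus\{0\}$. Thus the functions $v_m(z^n)$ form a blow-up sequence for (3), with $\lambda=n^2m/\int We^{v_m}$. ∎
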